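# An asymptotically sharp rank bound for free actions on products of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rank conjecture predicts that if $(\mathbb Z/p)^r$ acts freely on a product of $k$ spheres, then $r\leqslant k$. It was recently proved for $p=2$, and it is open for odd $p$. We prove an asymptotic form of it: $r\leqslant(1+\varepsilon)k$ as soon as $p$ exceeds an explicit bound depending only on $\varepsilon$ and on the average dimension of the spheres. The number of spheres is arbitrary, and so is the action on homology. The proof compares the growth of the Betti numbers of the components of the free loop space of the orbit space. We do not obtain the exact inequality $r\leqslant k$.

***Key words and phrases—*** Free actions, products of spheres, rank conjecture, free loop spaces, Smith inequality, Steenrod powers.

## Introduction

### Motivations

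The group $(\mathbb Z/p)^k$ acts freely on any product of $k$ odd-dimensional spheres, by rotating each factor. The *rank conjecture* asserts that one cannot do better: if $G=(\mathbb Z/p)^r$ acts freely on a finite complex
$$X\simeq S^{n_1}\times\dots\times S^{n_k},$$
then $r\leqslant k$. Write $d:=n_1+\dots+n_k$ for the total dimension and $n:=d/k$ for the average dimension. The main known cases are the following.

1. The conjecture holds for $k\leqslant 2$, by work of Smith, Conner and Heller ([Smi44], [Con57], [Hel59]).
2. For spheres of equal dimension, it was proved by Carlsson for homologically trivial actions ([Car82]), and by Adem and Browder for all actions when $p$ is odd ([AB88]). Okutan and Yalçın treated dimensions which are large compared with their differences ([OY13]).
3. Hanke proved it for $p>3d$, with $k$ replaced by the number of odd-dimensional factors ([Han09]). This parallels the theorem of Allday and Halperin on torus actions ([AH78]).
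4. VandeBogert proved it in full for $p=2$ ([Van26]).

Now fix an odd prime and a bound on the dimensions of the spheres, and let their number grow. Unless the dimensions are all equal, the results above eventually say nothing, since Hanke's hypothesis reads $k<p/3n$. Two general linear bounds remain. For homologically trivial actions, Browder showed that $r$ is at most the number of positive degrees in which $X$ has homology ([Bro83]), which is typically close to $nk$. For arbitrary actions, an inequality of VandeBogert and Walker announced in [Van26] gives $r\leqslant k(p-1)/\log_2p$. Neither slope approaches the conjectured value $1$ as $p$ grows.

In this paper we show that the optimal slope does tend to $1$. To our knowledge, no earlier published bound for spheres of unequal dimensions at odd primes is both uniform in $k$ and asymptotically sharp.

### Outline of the paper

Section 1 collects the facts from equivariant cohomology that we need. In Section 2 we prove an inequality of Smith type for free loop spaces: the Betti numbers of all loops, up to degree $D$, are bounded by those of the components containing the $p$-fold iterates, up to degree $pD+O(1)$. In Section 3 we apply it to the orbit space $X/G$. When $X$ is simply connected, the free loop space of $X/G$ has $p^r$ components, and all $p$-fold iterates lie in one of them. The Betti sums grow like $D^k$, so passing from $D$ to $pD$ costs a factor $p^k$. Comparing $p^r$ with $p^k$ gives the following.

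**Theorem** (Proposition 3.3.1, Corollaries 3.3.2 and 3.3.3). *Let $p$ be an odd prime, and let $G=(\mathbb Z/p)^r$ act freely on a finite CW complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$, where $k\geqslant1$ and all $n_i\geqslant 1$. Put $d=\sum n_i$ and $n=d/k$.*

1. *The subgroup of $G$ acting trivially on $H^*(X;\mathbb Q)$ has rank $s\geqslant r-k/(p-1)$, and*
$$p^{\,s-k}\leqslant\binom{d+s}{s}.$$
2. *If $p>n+1$, then*
$$r\leqslant\left(\frac{1+\ln p}{\ln p-\ln(n+1)}+\frac1{p-1}\right)k.$$
3. *If $0<\varepsilon\leqslant1$ and $p\geqslant\big(e(n+1)\big)^{3/\varepsilon}$, then $r\leqslant(1+\varepsilon)k$.*

This falls short of the rank conjecture, because $\varepsilon$ cannot be taken to be $0$ in our argument. Section 4 locates the loss.

The method has several antecedents. Extracting a factor $p^r$ from a cyclic symmetry, and bounding it by non-equivariant homology, is the strategy of [Van26] for $p=2$. Cutting loops by means of a Thom class comes from string topology (see [GH09]). The inequality of Section 2 is an elementary relative, keeping track of degrees, of the Smith inequalities that Seidel and Shelukhin–Zhao obtain from equivariant pair-of-pants products ([Sei15], [SZ21]). Analogues for Hochschild homology are in [Kal08] and [LT16], and energy sublevel sets whose levels differ by a factor $p$ are compared in [Geo26]. Our proof does not rely on the results of these papers.

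### Possible future developments

We use only two properties of the free loop space of a simply connected product of spheres: its homology has no odd torsion, and its Betti numbers grow polynomially. The argument therefore applies to other spaces as well (Porism 3.2.4). Sharper bounds would follow from a better understanding of the mod $p$ homology of the spaces of non-contractible loops in $X/G$.

### Notations, conventions and main references

- The letter $p$ denotes an odd prime, $\mathbb F$ the field with $p$ elements, and $C$ the cyclic group of order $p$, with generator $\sigma$.
- Cohomology is singular, with coefficients in $\mathbb F$ unless others are displayed.
- For a space $W$ and a field $\Bbbk$, we put $B_D(W;\Bbbk):=\sum_{i\leqslant D}\dim H^i(W;\Bbbk)$ and $B_D(W):=B_D(W;\mathbb F)$.
- A free action on a CW complex permutes the cells freely. The Theorem extends to continuous free actions on finite complexes and closed manifolds, since the orbit space is then a compact ANR and has the homotopy type of a finite complex ([Wes77]).
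- We refer to [SE62] for Steenrod's construction and to [FHT01] for rationalization.

## 1. Equivariant cohomology

The material in this section is classical.

### 1.1. Main definitions and notations

**1.1.1.** For a $C$-space $W$ we write $H^*_C(W):=H^*(EC\times_CW)$, and likewise for pairs. This is a module over $H^*(BC)=\mathbb F[u]\otimes\Lambda(v)$, where $|u|=2$ and $|v|=1$. We put $w_{2a}:=u^a$ and $w_{2a+1}:=u^av$, so that $w_aw_b=w_{a+b}$ whenever $b$ is even. If $C$ acts trivially on $W$, then
$$H^N_C(W)=\bigoplus_{i\leqslant N}w_{N-i}\times H^i(W).$$

**Lemma 1.1.2.** *For every $C$-space $W$ and every $N\geqslant0$ we have $\dim H^N_C(W)\leqslant B_N(W)$.*

*Proof.* By the Serre spectral sequence, the left-hand side is at most $\sum_{i\leqslant N}\dim H^{N-i}(C;H^i(W))$. The periodic resolution shows that each $H^a(C;V)$ is a subquotient of $V$. ∎

**1.1.3.** We let $C$ act on $p$-tuples, indexed by $\mathbb Z/p$, by $(\sigma z)_j=z_{j+1}$. For $m\geqslant1$, consider the real representation
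$$E:=\Big\{z\in(\mathbb R^m)^p:\ \sum_jz_j=0\Big\}.$$
It has dimension $m(p-1)$ and no nonzero fixed vector, so it is a sum of nontrivial complex characters. Hence it has a Thom class $\vartheta\in H_C^{m(p-1)}(E,E\smallsetminus0)$. The restriction of $\vartheta$ to the origin is the product of the first Chern classes of these characters, which is a nonzero multiple of $w_{m(p-1)}$.

### 1.2. Steenrod's power construction

**1.2.1.** Let $W$ be a space, and let $\Delta\colon W\to W^p$ be the diagonal, which is equivariant for the trivial action on $W$. Every $x\in H^j(W)$ has an *external power* $P(x)\in H_C^{pj}(W^p)$, natural in $W$. It satisfies
$$\Delta^*P(x)\ \in\ a_j\,w_{(p-1)j}\times x\ +\ \bigoplus_{j<i\leqslant pj}w_{pj-i}\times H^i(W),\tag{1.2.2}$$
where $a_j\in\mathbb F$ is a nonzero constant depending only on $j$ ([SE62, Chapters VII and VIII]). Formula (1.2.2) expresses that the zeroth Steenrod power is the identity and that there are no operations of negative degree. The statement for arbitrary spaces follows from the one for complexes by CW approximation.

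## 2. Free loop spaces

### 2.1. Main definitions and notations

**2.1.1.** We write $LW$ for the space of continuous maps $\mathbb R/\mathbb Z\to W$, with the compact-open topology. The group $C$ acts on it by $(\sigma\gamma)(t)=\gamma(t+1/p)$. This action preserves every path component, because it extends to the circle. The *iteration map*
$$\iota\colon LW\longrightarrow LW,\qquad \iota(\gamma)(t):=\gamma(pt),$$
takes values in the fixed points. We regard it as an equivariant map whose source carries the trivial action.

**Definition 2.1.2.** A space is *of Euclidean type* if it is homotopy equivalent to a connected open subset of some $\mathbb R^m$, with $m\geqslant 1$.

**Lemma 2.1.3.** *Every connected covering space of a connected finite CW complex is of Euclidean type.*

*Proof.* The complex is homotopy equivalent to a finite polyhedron, hence to an open regular neighbourhood of it in a Euclidean space. The corresponding covering of this neighbourhood is a smooth manifold. It is second countable, since the covering has countably many sheets. Embed it properly in a Euclidean space and take an open tubular neighbourhood. ∎

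**Lemma 2.1.4.** *Let $M$ be homotopy equivalent to a product of $k$ spheres of dimensions at least $2$. Then for all $D\geqslant0$,*
$$1\leqslant B_D(LM;\mathbb Q)=B_D(LM)\leqslant(D+1)^k.$$

*Proof.* For $a\geqslant2$, the integral homology of $LS^a$ is finitely generated in each degree and has no odd torsion ([Zil77], [CJY04]). Its Poincaré series over $\mathbb Q$ or $\mathbb F$ is
$$\frac{1+z^a}{1-z^{a-1}}\quad(a\text{ odd}),\qquad\qquad 1+\frac{z^{a-1}+z^a}{1-z^{2a-2}}\quad(a\text{ even}).$$
All coefficients are $0$ or $1$. The claim follows from the Künneth formula. ∎

### 2.2. A Smith inequality for iterated loops

The classical Smith inequality is of no use for a free loop space, whose total Betti number is usually infinite. The following version controls the degrees involved.

**Proposition 2.2.1.** *Let $Y\subseteq\mathbb R^m$ be open, and let $L'\subseteq LY$ be a union of path components containing $\iota(LY)$. Then for all $D\geqslant0$,*
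$$B_D(LY)\leqslant B_{pD+m(p-1)}(L').$$

For the proof, we attach to each cohomology class of $LY$ an equivariant class from which it can be recovered.

**Construction 2.2.2.** For $\gamma\in LY$, let $b(\gamma):=\frac1p\sum_j\gamma(j/p)\in\mathbb R^m$. This point is unchanged when $\gamma$ is replaced by $\sigma\gamma$. Thus
$$\delta\colon LY\longrightarrow E,\qquad\delta(\gamma):=\big(\gamma(j/p)-b(\gamma)\big)_{j\in\mathbb Z/p}$$
is an equivariant map to the representation of 1.1.3. Put $\Theta:=\delta^{-1}(0)$.

Let $\mathcal U\subseteq LY$ be the set of loops for which all the segments $[b(\gamma),\gamma(j/p)]$ lie in $Y$. It is an invariant open neighbourhood of the closed set $\Theta$. For $\gamma\in\mathcal U$, let $q_j(\gamma)$ be the loop which spends one third of its time on each of the following paths, in this order:

- the segment from $b(\gamma)$ to $\gamma(j/p)$;
- the restriction of $\gamma$ to $[j/p,(j+1)/p]$;
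- the segment from $\gamma((j+1)/p)$ to $b(\gamma)$.

Since $q_j(\sigma\gamma)=q_{j+1}(\gamma)$, we obtain a continuous equivariant map $q\colon\mathcal U\to(LY)^p$.

For $x\in H^j(LY)$, we define $\Phi(x)\in H_C^{pj+m(p-1)}(LY)$ as the image of $q^*P(x)\smile\delta^*\vartheta$ under
$$H_C^*(\mathcal U,\mathcal U\smallsetminus\Theta)\cong H^*_C(LY,LY\smallsetminus\Theta)\longrightarrow H_C^*(LY),$$
where the isomorphism is excision. We do not need $\Phi$ to be additive.

**Lemma 2.2.3.** *For $x\in H^j(LY)$, the class $\iota^*\Phi(x)$ is a nonzero scalar multiple of $w_{(p-1)(j+m)}\times x$, plus terms in $H^*(BC)\otimes H^{>j}(LY)$.*

*Proof.* The map $\iota$ takes values in $\Theta\subseteq\mathcal U$, and $\delta\circ\iota=0$. Hence $\iota^*\Phi(x)$ is the product of $(q\circ\iota)^*P(x)$ with the restriction of $\vartheta$ to the origin. By 1.1.3, the latter is a nonzero multiple of $w_{m(p-1)}$.

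Moreover $q\circ\iota=\Delta\circ\rho$, where $\rho\colon LY\to LY$ adds a constant path at each end of a loop. The map $\rho$ is homotopic to the identity, and $C$ acts trivially on its source and target. So $(q\circ\iota)^*P(x)=\Delta^*P(x)$, and (1.2.2) gives the claim. ∎

*Proof of Proposition 2.2.1.* Put $N:=pD+m(p-1)$. Take finitely many linearly independent homogeneous classes $x_\alpha\in H^{j_\alpha}(LY)$ with $j_\alpha\leqslant D$, and set
$$y_\alpha:=w_{p(D-j_\alpha)}\,\Phi(x_\alpha)\in H^N_C(LY).$$
The integer $(p-1)(j_\alpha+m)$ is even. So by Lemma 2.2.3, $\iota^*y_\alpha$ is a nonzero multiple of $w_{N-j_\alpha}\times x_\alpha$, plus terms in $H^*(BC)\otimes H^{>j_\alpha}(LY)$.

The classes $\iota^*y_\alpha$ are linearly independent. Indeed, given a nontrivial relation, let $j$ be the least degree $j_\alpha$ occurring in it. Its component in $w_{N-j}\times H^j(LY)$ would be a nontrivial relation among the $x_\alpha$ of degree $j$.

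Since $\iota$ factors through $L'$, the restrictions of the $y_\alpha$ to $H^N_C(L')$ are linearly independent too. By Lemma 1.1.2 there are at most $B_N(L')$ of them. ∎

## 3. Loops in orbit spaces

In Subsections 3.1 and 3.2 we work in the following setting. The set $Y\subseteq\mathbb R^m$ is open and connected, with fundamental group $G=(\mathbb Z/p)^r$. Its universal cover $\pi\colon M\to Y$ is homotopy equivalent to a product of $k\geqslant1$ spheres, each of dimension at least $2$, with total dimension $d$. We triangulate $Y$ and lift the triangulation to $M$. Subsection 3.3 reduces the general case to this one.

Since $G$ is abelian, the path components $L_gY$ of $LY$ are indexed by the elements $g\in G$. Since $g^p=1$ for every $g$, the iteration map takes values in the component $L_1Y$ of contractible loops. Lifting loops identifies $L_1Y$ with $(LM)/G$.

### 3.1. The component of contractible loops

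**Proposition 3.1.1.** *For all $D\geqslant0$,*
$$B_D(L_1Y)\leqslant\binom{d+r}{r}B_D(LM).$$

We take for $EG$ the product of $r$ copies of $S^\infty$, each with its standard cell structure having one free orbit of cells in every dimension. Let $K$ be the $d$-skeleton of $EG$. The cells of $K/G$ correspond to the $r$-tuples of non-negative integers with sum at most $d$, so there are $\binom{d+r}{r}$ of them.

**Lemma 3.1.2.** *There is a $G$-equivariant map $\varphi\colon M\to K$.*

*Proof.* We first show that $H^i(Y;\mathcal A)=0$ for every $i>d$ and every $\mathbb ZG$-module $\mathcal A$, regarded as a local system. As $Y$ is finite dimensional, there is a largest $i$ for which the functor $H^i(Y;-)$ is nonzero. This functor is right exact, so it is nonzero on some free module $\mathbb ZG\otimes A$, where $A$ is a free abelian group. Since $G$ is finite, this module is coinduced from the trivial subgroup, and therefore
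$$H^i(Y;\mathbb ZG\otimes A)\cong H^i(M;A).$$
But $M$ is homotopy equivalent to a complex of dimension $d$, so $i\leqslant d$.

Equivariant maps $M\to K$ correspond to sections of the bundle $(M\times K)/G\to Y$. Its fibre $K$ is $(d-1)$-connected, and in particular simply connected. The obstructions to a section thus lie in the groups $H^{i+1}(Y;\pi_iK)$ with $i\geqslant d$, all of which vanish. ∎

*Proof of Proposition 3.1.1.* Put $W:=(LM\times K)/G$. The equivariant map $\gamma\mapsto(\gamma,\varphi(\gamma(0)))$ induces a section of the projection $W\to(LM)/G$. So $L_1Y$ is a retract of $W$, and $B_D(L_1Y)\leqslant B_D(W)$.

On the other hand, $W\to K/G$ is a fibre bundle with fibre $LM$. Build $K/G$ one cell at a time. When a cell of dimension $a$ is attached, the relative cohomology of the preimages is $H^{*-a}(LM)$, so $B_D$ increases by at most $B_D(LM)$. Counting the cells gives the result. ∎

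### 3.2. Comparison with the other components

**Proposition 3.2.1.** *If $G$ acts trivially on $H^*(M;\mathbb Q)$, then*
$$p^{\,r-k}\leqslant\binom{d+r}{r}.$$

The missing ingredient is a lower bound for each of the $p^r$ components of $LY$. Rational homology provides one.

**Lemma 3.2.2.** *If $G$ acts trivially on $H^*(M;\mathbb Q)$, then for all $g\in G$ and $D\geqslant0$,*
$$B_D(L_gY)\geqslant B_D(L_gY;\mathbb Q)=B_D(LM;\mathbb Q).$$

*Proof.* By the transfer, $H^*(Y;\mathbb Q)=H^*(M;\mathbb Q)^G$. So $\pi$ is a rational homology equivalence.

Let $\ell\colon M\to M_{\mathbb Q}$ be a rationalization ([FHT01, §9]). Thus $M_{\mathbb Q}$ is simply connected, its homotopy groups are rational vector spaces, and $\ell$ is a rational homology equivalence. Replace $\pi$ by the inclusion into its mapping cylinder. The obstructions to extending $\ell$ lie in the groups $H^{i+1}(Y,M;\pi_iM_{\mathbb Q})$, with constant coefficients, and these vanish. We get a map $f\colon Y\to M_{\mathbb Q}$ with $f\circ\pi\simeq\ell$, and $f$ is again a rational homology equivalence.

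Evaluation at $0$ gives a map of fibrations
$$\begin{array}{ccccc}\Omega_gY&\longrightarrow&L_gY&\longrightarrow&Y\\ \downarrow&&\downarrow&&\downarrow\\ \Omega M_{\mathbb Q}&\longrightarrow&LM_{\mathbb Q}&\longrightarrow&M_{\mathbb Q},\end{array}$$
where $\Omega_gY$ is the component of $g$ in the based loop space. Concatenation with a fixed loop in the class $g$, and with its image under $f$, identifies the left-hand map up to homotopy equivalence with
$$\Omega(f\circ\pi)\colon\ \Omega_1Y=\Omega M\longrightarrow\Omega M_{\mathbb Q}.$$
This is a rational homology equivalence, because $f\circ\pi$ is a rational homology equivalence of simply connected spaces ([FHT01, Theorem 8.6]).

It follows that the local system $H_*(\Omega_gY;\mathbb Q)$ on $Y$ is pulled back from $M_{\mathbb Q}$, and so is constant. The map of rational Serre spectral sequences is then an isomorphism on $E^2$. Hence $H_*(L_gY;\mathbb Q)\cong H_*(LM_{\mathbb Q};\mathbb Q)$. The same comparison for $\ell$ gives $H_*(LM;\mathbb Q)\cong H_*(LM_{\mathbb Q};\mathbb Q)$, which proves the equality in the statement.

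The inequality follows from the universal coefficient theorem once we know that each $H_i(L_gY;\mathbb Z)$ is finitely generated. For a finitely generated $\mathbb ZG$-module $\mathcal A$, the spectral sequence
$$H_a(G;H_b(M;\mathcal A))\Rightarrow H_{a+b}(Y;\mathcal A)$$
shows that each $H_i(Y;\mathcal A)$ is finitely generated. The groups $H_b(\Omega_gY;\mathbb Z)\cong H_b(\Omega M;\mathbb Z)$ are finitely generated as well. The integral Serre spectral sequence of $L_gY\to Y$ now gives what we need. ∎

*Proof of Proposition 3.2.1.* Put $A:=\binom{d+r}{r}$ and $\beta(D):=B_D(LM;\mathbb Q)$. By Lemma 2.1.4, we also have $\beta(D)=B_D(LM)$. Applying in turn Lemma 3.2.2, Proposition 2.2.1 with $L'=L_1Y$, and Proposition 3.1.1, we obtain
$$p^r\beta(D)\ \leqslant\ B_D(LY)\ \leqslant\ B_{pD+m(p-1)}(L_1Y)\ \leqslant\ A\,\beta\big(pD+m(p-1)\big).\tag{3.2.3}$$
The integers $D_j:=m(p^j-1)$ satisfy $D_0=0$ and $D_{j+1}=pD_j+m(p-1)$. Using (3.2.3) $j$ times, and then Lemma 2.1.4, gives
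$$p^{rj}\leqslant A^j\beta(D_j)\leqslant A^j(mp^j)^k.$$
Taking $j$-th roots and letting $j\to\infty$, we find $p^r\leqslant Ap^k$. ∎

**Porism 3.2.4.** The same proof applies if $M$ is homotopy equivalent to any simply connected finite complex of dimension $d\geqslant2$ such that $H_*(LM;\mathbb Z)$ has no $p$-torsion and $B_D(LM;\mathbb Q)=O(D^\kappa)$. When $G$ acts trivially on $H^*(M;\mathbb Q)$, it gives $p^{r-\kappa}\leqslant\binom{d+r}{r}$.

### 3.3. Arbitrary products of spheres

We now allow circle factors and any action on homology. Throughout this subsection, $G=(\mathbb Z/p)^r$ acts freely on a finite CW complex $X\simeq S^{n_1}\times\dots\times S^{n_k}$, where $k\geqslant1$ and all $n_i\geqslant1$. As before, $d=\sum n_i$ and $n=d/k$.

**Proposition 3.3.1.** *Let $G_0\subseteq G$ be the subgroup acting trivially on $H^*(X;\mathbb Q)$, and let $s$ be its rank. Then*
$$r-s\leqslant\frac k{p-1}\qquad\text{and}\qquad p^{\,s-k}\leqslant\binom{d+s}{s}.$$

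*Proof.* Let $I:=H^{>0}(X;\mathbb Q)$, so that $I/I^2$ has dimension $k$. An element of $G$ acting trivially on $I/I^2$ acts trivially on every $I^a/I^{a+1}$. Its action on $H^*(X;\mathbb Q)$ is then unipotent and of finite order, hence trivial. Thus $G_0$ is the kernel of the action on $I/I^2$.

Every nontrivial irreducible rational representation of $G$ has dimension $p-1$ and a kernel of index $p$. The representation $I/I^2$ has at most $k/(p-1)$ such summands, which proves the first inequality.

For the second, let $c$ be the number of circle factors. The universal cover $\widetilde X$ is homotopy equivalent to the product of the other $k-c$ spheres, of total dimension $d-c$. The group $G_0$ acts trivially on $H_1(X;\mathbb Z)=\pi_1X=\mathbb Z^c$. So $\Gamma:=\pi_1(X/G_0)$ is a central extension
$$1\longrightarrow\mathbb Z^c\longrightarrow\Gamma\longrightarrow G_0\longrightarrow1.$$
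The transfer to this central subgroup is the homomorphism $\Gamma\to\mathbb Z^c$ given by $\gamma\mapsto\gamma^{|G_0|}$. Let $T$ be its kernel. It meets $\mathbb Z^c$ trivially, so it embeds in $G_0$, and $T\cong(\mathbb Z/p)^t$ for some $t\leqslant s$. The group $\Gamma/T$ embeds in $\mathbb Z^c$, so it is generated by $c$ elements. Since it surjects onto $G_0/T$, we get
$$s-t\leqslant c.$$

The group $T$ acts freely on $\widetilde X$. The map $H^*(X;\mathbb Q)\to H^*(\widetilde X;\mathbb Q)$ is surjective and $T$-equivariant, so $T$ acts trivially on $H^*(\widetilde X;\mathbb Q)$.

If $c=k$, then $\widetilde X$ is contractible and finite dimensional, which forces $T=1$. In this case $s\leqslant k$, and the second inequality is clear. If $c<k$, Lemma 2.1.3 lets us replace $\widetilde X/T$ by a connected open subset of a Euclidean space, to which Proposition 3.2.1 applies. Therefore
$$p^{\,s-k}\leqslant p^{\,t-(k-c)}\leqslant\binom{d-c+t}{t}\leqslant\binom{d+s}{s}.\qquad∎$$

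**Corollary 3.3.2.** *For every real number $\lambda$ with $1<\lambda<p$,*
$$r\leqslant\frac{k\ln p+d/(\lambda-1)}{\ln p-\ln\lambda}+\frac k{p-1}.$$
*In particular, if $p>n+1$, then*
$$r\leqslant\left(\frac{1+\ln p}{\ln p-\ln(n+1)}+\frac1{p-1}\right)k.$$

*Proof.* The binomial theorem gives $\binom{d+s}{s}\lambda^{-s}(1-\lambda^{-1})^d\leqslant1$. Hence, by Proposition 3.3.1,
$$(s-k)\ln p\ \leqslant\ s\ln\lambda+d\ln\Big(1+\frac1{\lambda-1}\Big)\ \leqslant\ s\ln\lambda+\frac d{\lambda-1}.$$
Solve for $s$ and use $r\leqslant s+k/(p-1)$. For the second assertion take $\lambda=n+1$, so that $d/(\lambda-1)=k$. ∎

**Corollary 3.3.3.** *If $0<\varepsilon\leqslant1$ and $p\geqslant\big(e(n+1)\big)^{3/\varepsilon}$, then $r\leqslant(1+\varepsilon)k$.*

*Proof.* Put $a:=1+\ln(n+1)$, so that $\ln p\geqslant3a/\varepsilon$. Then $\ln p-\ln(n+1)\geqslant2a/\varepsilon$, and $p-1\geqslant\ln p\geqslant3/\varepsilon$. Corollary 3.3.2 gives
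$$\frac rk\leqslant1+\frac a{\ln p-\ln(n+1)}+\frac1{p-1}\leqslant1+\frac\varepsilon2+\frac\varepsilon3.\qquad∎$$

**Example 3.3.4.** Let $X\simeq(S^3)^a\times(S^5)^a$, so that $k=2a$ and $n=4$. Hanke's theorem applies only while $k<p/12$. Browder's bound for homologically trivial actions is $4k-O(1)$. Corollary 3.3.2 gives $r<1.9\,k$ for every $p\geqslant101$, every $a\geqslant 1$ and every free action.

## 4. Conjectures and open problems

### 4.1. The optimal slope

**4.1.1.** For $n\geqslant1$, let $c(p,n)$ be the supremum of $r/k$ over all free actions of groups $(\mathbb Z/p)^r$ on finite complexes homotopy equivalent to a product of $k$ spheres of average dimension at most $n$. Here $k\geqslant1$ is arbitrary. The standard actions and Corollary 3.3.2 show that
$$1\leqslant c(p,n)\leqslant1+O_n\!\left(\frac1{\ln p}\right),\qquad\text{so}\qquad\lim_{p\to\infty}c(p,n)=1.$$
The rank conjecture says that $c(p,n)=1$ for all $p$ and $n$. The next step would be the following special case, which we have not proved.

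**Conjecture 4.1.2.** *For every $n\geqslant 1$, one has $c(p,n)=1$ for all sufficiently large primes $p$.*

### 4.2. Where the argument loses

**Warning 4.2.1.** The constant in Proposition 3.1.1 cannot be replaced by one that is subexponential in $k$. Let $M=(S^3)^k$, regarded as a Lie group, and let $G=(\mathbb Z/p)^k\subseteq M$ act by left translations, with one cyclic factor in each $S^3$. The map $\gamma\mapsto(\gamma(0),\gamma(0)^{-1}\gamma)$ gives
$$LM\cong M\times\Omega M\qquad\text{and}\qquad(LM)/G\cong(M/G)\times\Omega M.$$
The total mod $p$ Betti numbers of $M/G$ and $M$ are $4^k$ and $2^k$. Hence $B_D((LM)/G)/B_D(LM)$ tends to $2^k$.

**4.2.2.** The upper bound in (3.2.3) counts torsion classes, while the lower bound counts only rational ones. By Warning 4.2.1, a proof of Conjecture 4.1.2 along these lines would have to strengthen Lemma 3.2.2, by producing $p$-torsion in the homology of the components $L_gY$ with $g\neq1$.
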